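# Free energy smoothness of the ordered XY and Heisenberg models with power-law couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the classical XY and Heisenberg ferromagnets on $\mathbb Z^d$, in any dimension, with couplings comparable to $|x|^{-d-s}$ for some $0<s<d$. We prove that the free energy and the spontaneous magnetisation are infinitely differentiable in the temperature on the entire ordered phase. No transition of finite order can therefore occur inside that phase, although it is massless. In dimensions one and two this covers every power law for which the models order. In higher dimensions it covers the nearest-neighbour models with an arbitrarily weak power-law tail, which may have finite variance. The proof exchanges the tail for a magnetic field, scale by scale, and controls each exchange with the Lee–Yang theorem. It uses neither reflection positivity nor monotonicity in the temperature.

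## 1. Preface

### 1.1. Ehrenfest's picture below the critical temperature

Ehrenfest assigns to a phase transition the order of the first derivative of the free energy that misbehaves. For a ferromagnet one expects a single transition, at the onset of magnetisation. Two regularity statements are needed to justify this, one on each side of the critical point.

D'Alimonte and Lammers [DL26] recently proved that the free energy of the nearest-neighbour XY model is analytic throughout the phase of exponential decay. This article concerns the other side. We ask whether a second transition can hide inside the ordered phase.

### 1.2. Regularity away from criticality

Non-perturbative proofs of regularity usually pass through exponential mixing. This is the case for Ott's work on the Ising model [Ott20], and for [DL26], where the Gibbs measure is coded by independent variables with exponentially small information clusters.

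That route is closed once a continuous symmetry is broken. The transverse correlations are then not even summable. Existing expansions for the ordered phase require very low temperature: see the renormalisation group analysis of Balaban [Bal95], and the asymptotic expansions of Bricmont, Fontaine, Lebowitz, Lieb and Spencer [BFLLS81] and of Giuliani and Ott [GO23]. Apart from mean-field and exactly solvable cases, we know of no earlier proof of smoothness on a whole phase with broken continuous symmetry.

### 1.3. Background on power-law couplings

For the couplings $|x|^{-d-s}$, the models are magnetised at low temperature precisely when $d\geq3$ or $s<d$ [KP76, FILS78]. The dipolar exponent $|x|^{-3}$ in the plane is an example. For $s>2$ the couplings have finite variance, and the large-scale behaviour is expected to be that of the nearest-neighbour model.

### 1.4. Background on the method

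Our main external input is the Lee–Yang theorem for vector spins, due to Asano, Suzuki–Fisher, Dunlop and Lieb–Sokal. We use it in the form recorded by Fröhlich and Rodriguez [FR12].

The principle that a weak interaction of long range acts as a mean field goes back to Kac and to Lebowitz and Penrose [LP66]. We implement it with Polchinski's equation [Pol84] and the Hubbard–Stratonovich transformation. Expanding by repeated integration by parts, with a priori bounds on the remainder, is the idea of [BFLLS81].

What we add is a cascade of such expansions. The Lee–Yang theorem supplies their small parameter at every ordered temperature, and the cascade loses almost no regularity in $\beta$.

## 2. Main results

Let $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$. A *kernel* is an even summable function $U:\mathbb Z^d\to\mathbb R$. It is *ferromagnetic* if $U(x)\geq0$ for $x\neq0$. On $\mathbb T_L$, kernels are periodised and act by convolution. Momenta $p$ range over $\frac{2\pi}L\mathbb Z^d\cap(-\pi,\pi]^d$, and $\hat U(p)=\sum_xU(x)e^{ip\cdot x}$.

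### 2.1. Free energy and magnetisation in the ordered phase

**Definition 2.1 (Spin $O(N)$ model).** For a kernel $U$ and a field $\mathbf h\in(\mathbb C^N)^{\mathbb T_L}$, let
$$Z_L(U,\mathbf h)=\int_{(\mathbb S^{N-1})^{\mathbb T_L}}\exp\Big(\tfrac12\sum_{x,y}U(x-y)\,\sigma_x\cdot\sigma_y+\sum_x\mathbf h_x\cdot\sigma_x\Big)\,\mathrm d\sigma .$$
Write $\langle\cdot\rangle_{U,\mathbf h}$ for the normalised expectation, which does not depend on $U(0)$. A real number $h$ stands for the constant field $he_1$. Set
$$f_L(U,h)=L^{-d}\log Z_L(U,h),\qquad M_L(U,h)=\langle\sigma_0^1\rangle_{U,h}.$$
Let $f=\lim_Lf_L$, and let $M(U,h)$ be the right derivative of $f(U,\cdot)$ at $h$. The case $N=2$ is the XY model and the case $N=3$ is the Heisenberg model.

Throughout, we fix $d\geq1$, $N\in\{2,3\}$, $s\in(0,d)$, and a kernel $J$ with $J(0)=0$ and
$$c\,|x|^{-d-s}\leq J(x)\leq C\,|x|^{-d-s}\qquad(x\neq0)\tag{2.1}$$
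for some $c,C>0$. The *free energy*, the *spontaneous magnetisation* and the *ordered phase* are
$$\mathfrak f(\beta)=f(\beta J,0),\qquad\mathfrak m(\beta)=M(\beta J,0),\qquad\mathcal O=\{\beta>0:\mathfrak m(\beta)>0\}.$$

**Theorem 2.2 (Smoothness on the ordered phase).** *The set $\mathcal O$ is open, and $\mathfrak f$ and $\mathfrak m$ are infinitely differentiable on $\mathcal O$.*

For the XY model, Ginibre's inequality [Gin70] and [FILS78] then give $\mathcal O=(\beta_c,\infty)$, where $\beta_c<\infty$ is the magnetisation threshold. The theorem also applies, for every $\delta>0$, to
$$J(x)=\mathbf 1_{|x|=1}+\delta|x|^{-d-s}.$$

**Remark 2.3 (Scope).** We prove smoothness and not analyticity. The lower bound in (2.1) is essential to the argument, so the strictly nearest-neighbour models are not covered.

The restriction $N\leq3$ enters only through Theorem 4.1, and our results hold for every $N\geq2$ for which that statement does. A Lee–Yang theorem for all $N$ has just been announced [Sun26]. We do not use it.

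### 2.2. Correlation functions vary slowly with the temperature

Set $\nu=\min(s,1)/4$ and $h_L=L^{-\nu}$. For a finite list $A$ of indices $a=(x,i)$, let $\sigma_A=\prod_{(x,i)\in A}\sigma_x^i$. Theorem 2.2 follows from two statements, the second of which is the core of the article.

**Proposition 2.4 (Stability of order).** *Every point of $\mathcal O$ is interior to a compact interval $I$ with $\inf_I\mathfrak m>0$. On any such interval,*
$$0\leq M(\beta J,h)-\mathfrak m(\beta)\leq Ch^{1-s/d}.$$

**Theorem 2.5 (Subpolynomial derivative bounds).** *Let $I$ be a compact interval with $\inf_I\mathfrak m>0$. For all fixed $k$ and $n$, as $L\to\infty$,*
$$\sup_{\beta\in I}\ \sup_{|A|=n}\ \big|\partial_\beta^k\langle\sigma_A\rangle_{\beta J,h_L}\big|\leq L^{o(1)}.$$

## 3. Proof overview and article organisation

### 3.1. Organisation of the proof of Theorem 2.5

Part I collects estimates in a positive field that are uniform in the volume. Part II lowers the field.

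- **Bounds in a field (Section 4).** In a field $h$, each derivative in the couplings costs at most $h^{-2}$. The longitudinal susceptibility is strictly smaller than the transverse one.
- **Trading couplings for a field (Sections 5 and 6).** Removing an interaction of range $\ell$ and total strength $\kappa$ is compensated by adding $\kappa M$ to the field, with an error of order $(h\ell^d)^{-1}$. The tail of $J$ contains such an interaction with $\kappa\asymp\ell^{-s}$. As $s<d$, the error is small even for some $h\ll\kappa$. This yields Proposition 2.4.
- **A cascade of fields (Sections 7 and 8).** Finitely many trades link the model in the field $h_L$ to a ferromagnet in a field $L^{-a_0}$, where $a_0$ is arbitrarily small. In the latter model, derivatives are cheap.
- **Transferring regularity (Section 9).** At each trade we expand the weak-field correlations, to all orders, in terms of the strong-field ones. A Ward identity and an infrared estimate control the small denominators caused by spin waves.

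### 3.2. Proof of Theorem 2.2 conditional on Proposition 2.4 and Theorem 2.5

Openness is part of Proposition 2.4. Fix an interval $I$ as in that proposition.

Cutting $\mathbb T_L$ or $\mathbb T_{nL}$ into free boxes of side $L$ changes the exponent by at most $C\sum_xJ(x)\min(1,|x|/L)$ per site. Hence
$$|f_L(\beta J,h)-f(\beta J,h)|\leq CL^{-2\nu}$$
uniformly in $\beta\in I$ and in $h$. Convexity in $h$ gives
$$\mathfrak m(\beta)-CL^{-\nu}\leq M_L(\beta J,h_L)\leq M(\beta J,2h_L)+CL^{-\nu}.\tag{3.1}$$

Let $u_L(\beta)$ be either $f_L(\beta J,h_L)$ or $M_L(\beta J,h_L)$. By the above and Proposition 2.4, $u_L$ converges uniformly on $I$ to $\mathfrak f$ or $\mathfrak m$ respectively, at a rate $L^{-c}$.

We have $\partial_\beta f_L=\frac12\sum_xJ(x)\langle\sigma_0\cdot\sigma_x\rangle$. Theorem 2.5 therefore gives $\|u_L\|_{C^k(I)}\leq L^{o(1)}$ for every $k$, in both cases. The Landau–Kolmogorov inequality
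$$\|u\|_{C^k(I)}\leq C_{n,I}\,\|u\|_{C^0(I)}^{1-k/n}\,\|u\|_{C^n(I)}^{k/n}\qquad(k\leq n)\tag{3.2}$$
with $n=2k$ yields
$$\|u_{2L}-u_L\|_{C^k(I)}\leq L^{-c/2+o(1)}.$$
Thus $(u_{2^j})_j$ is a Cauchy sequence in $C^k(I)$ for every $k$. ∎

# Part I. The model in a magnetic field

## 4. Field: Consequences of the Lee–Yang theorem

In this section $U$ is ferromagnetic, and no constant depends on $U$ or $L$. We write $\|g\|=\max_a|g_a|$, and $\nabla_g$ for the derivative in $\mathbf h$ along $g$. The vector $\mathbf m(\mathbf h)$ has entries $\langle\sigma_a\rangle_{U,\mathbf h}$.

**Theorem 4.1 (Lee–Yang theorem, [FR12, Section 2]).** *Let $N\in\{2,3\}$. If $\operatorname{Re}\mathbf h_x^1>\sum_{i\geq2}|\mathbf h_x^i|$ for all $x$, then $Z_L(U,\mathbf h)\neq0$.*

By rotation invariance, the coordinates may be taken in any orthonormal frame of $\mathbb R^N$.

### 4.1. Cauchy estimates

**Lemma 4.2 (Positivity).** *Suppose that $\mathbf h$ satisfies the condition of Theorem 4.1 in a frame with first vector $e$. Then $\operatorname{Re}\langle\sigma_x\cdot e\rangle_{U,\mathbf h}\geq0$ for all $x$.*

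*Proof.* The function $\phi(w)=Z_L(U,\mathbf h+we\mathbf 1_x)$ has no zeros in $\operatorname{Re}w\geq0$. It has the form $\int_{-1}^1e^{wt}\varrho(t)\,\mathrm dt$, where $\varrho$ is integrable, real-analytic on $(-1,1)$ and not identically zero. The support of $\varrho$ is thus $[-1,1]$. By the Paley–Wiener theorem,
$$\limsup_{t\to\infty}t^{-1}\log|\phi(\pm t)|=1.$$

We use a classical fact [Boa54, Section 7.8]. If an entire function $\phi$ of exponential type has no zeros in the right half-plane, and its growth rate at $+\infty$ is at least its growth rate at $-\infty$, then $|\phi(t)|\geq|\phi(-t)|$ for $t>0$. Letting $t\downarrow0$ gives $\operatorname{Re}(\phi'(0)/\phi(0))\geq0$. ∎

Given $h>0$, let $\mathcal B_r=\{\mathbf h:\|\mathbf h-he_1\|\leq rh\}$. If $F$ is holomorphic and bounded by one on $\mathcal B_r$, then Cauchy's formula gives, on $\mathcal B_{r/2}$,
$$|\nabla_{g_1}\cdots\nabla_{g_n}F|\leq C_{n,r}\,h^{-n}\prod_j\|g_j\|.\tag{4.1}$$

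For a kernel $V$, define
$$\Delta_V=\sum_{x,y,i}V(x-y)\,\partial_{(x,i)}\partial_{(y,i)},\qquad[V]=L^{-d}\sum_p|\hat V(p)|\leq\|V\|_1.$$
Expanding $V(x-y)$ in plane waves and applying (4.1) gives, on $\mathcal B_{r/2}$,
$$|\Delta_VF|\leq C_r\,h^{-2}\,[V].\tag{4.2}$$

Let $F=\langle\sigma_A\rangle_{U+tV,\mathbf h}$. Both $Z_L$ and $FZ_L$ solve the equation $\partial_t=\frac12\Delta_V$. Taking their quotient gives Polchinski's equation
$$\partial_tF=\tfrac12\Delta_VF+\nabla_{V\mathbf m}F.\tag{4.3}$$

**Lemma 4.3 (Bounds in a field).** *For $n\geq1$ and $k\geq0$ there are $r,C>0$ such that, for all $h\in(0,1]$, $|A|=n$, $\mathbf h\in\mathcal B_r$ and all kernels $V$,*
$$\Big|\partial_t^k\langle\sigma_A\rangle_{U+tV,\mathbf h}\big|_{t=0}\Big|\leq C\,\|V\|_1^k\,h^{1-n-2k}.$$

*Proof.* Start with $n=1$ and $k=0$. Consider the standard frame and its rotations by $\pi/6$ in the $(1,i)$-planes. Fields in $\mathcal B_{1/(4N)}$ satisfy the condition of Theorem 4.1 in each of these frames.

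Let $e$ be the first vector of one of them, and let $\|\eta\|\leq h/(8N)$. The function $w\mapsto\langle\sigma_x\cdot e\rangle_{U,he_1+w\eta}$ has non-negative real part for $|w|\leq2$, and its value at $0$ lies in $[0,1]$. By Carathéodory's inequality, its modulus at $w=1$ is at most $3$. These vectors $e$ span $\mathbb R^N$, so $\|\mathbf m\|\leq C$ on $\mathcal B_{1/(8N)}$.

For larger $n$, apply (4.1) to
$$\langle\sigma_A\sigma_a\rangle=\mathbf m_a\langle\sigma_A\rangle+\partial_a\langle\sigma_A\rangle.$$
For larger $k$, differentiate (4.3):
$$\partial_t^{k+1}F=\tfrac12\Delta_V\partial_t^kF+\sum_{j=0}^k\binom kj\nabla_{V\partial_t^j\mathbf m}\,\partial_t^{k-j}F.$$
The claim follows by induction from (4.1) and (4.2), shrinking the ball at each step. ∎

### 4.2. The two susceptibilities

In a constant field $h>0$, the covariance matrix $\Gamma$ of $\sigma$ is diagonal in the spin components, by reflection symmetry. Denote its first component by $\Gamma^\parallel$ and each of the others by $\Gamma^\perp$. Set
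$$\psi(p)=1-\frac{\hat\Gamma^\perp(p)}{\hat\Gamma^\perp(0)},\qquad\omega_U(p)=\hat U(0)-\hat U(p).$$

**Lemma 4.4 (Susceptibilities).** *Write $M=M_L(U,h)$. Then:*

1. *$\Gamma^\perp\geq0$ and $h\|\Gamma^\perp\|_1=M>0$.*
2. *$0\leq\psi<1$ and $\psi\leq\omega_U/(hM)$. Moreover, $\psi(np)\leq n^2\psi(p)$ for every integer $n$.*
3. *$h\|\Gamma^\parallel\|_1\leq(1-M^2/8)M$.*

*Proof.* Expanding the Gibbs weight in monomials shows that $\Gamma^\perp\geq0$. Let $\mathcal R_x$ generate the rotations of $\sigma_x$ in the $(1,2)$-plane. Integrating $\sum_x\mathcal R_x$ by parts against the component $\sigma_0^2$ gives the Ward identity in (1).

For (2) we use Mermin's argument [Mer67]. Let $W$ be the exponent in Definition 2.1, and put
$$\mathcal D=\sum_xe^{ip\cdot x}\mathcal R_x,\qquad X=\sum_xe^{-ip\cdot x}\sigma_x^2.$$
Integration by parts gives
$$L^dM=-\langle X\,\mathcal DW\rangle,\qquad\langle|\mathcal DW|^2\rangle=-\langle\bar{\mathcal D}\mathcal DW\rangle\leq L^d(\omega_U(p)+hM).$$
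By Cauchy–Schwarz, $\hat\Gamma^\perp(p)\geq M^2/(\omega_U(p)+hM)$. This gives the two upper bounds on $\psi$. The remaining claims hold because $\psi(p)$ is an average of $1-\cos(p\cdot x)$.

For (3), let $\epsilon_y\in\{\pm1\}$ be the sign of $\Gamma^\parallel(y)$. For $|w|<1$, let $g(w)$ be $\langle\sigma_0^1\rangle$ in the field
$$\mathbf h_y=h\,\frac{1+\epsilon_yw}{1-\epsilon_yw}\,e_1.$$
Then $\operatorname{Re}g\geq0$ by Lemma 4.2, $g(0)=M$, and $g'(0)=2h\|\Gamma^\parallel\|_1$. By the Schwarz lemma, the function
$$u(w)=\frac1w\,\frac{g(w)-M}{g(w)+M}$$
is bounded by one. Its value at $0$ is $h\|\Gamma^\parallel\|_1/M$.

At $r=1-M/2$ the field is real, so $g(r)\leq1$. Hence $u(r)\leq(1-M)/r\leq1-M/2$. Harnack's inequality for $\operatorname{Re}(1-u)$ now gives
$$\frac M2\leq\frac{1+r}{1-r}\,(1-u(0))\leq\frac4M\,(1-u(0)).\qquad∎$$

We have $\partial_hM_L=\hat\Gamma^\parallel(0)\geq0$. Integrating (3) therefore gives
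$$1\leq\frac{M_L(U,h')}{M_L(U,h)}\leq\Big(\frac{h'}h\Big)^{1-M_L(U,h)^2/8}\qquad(0<h\leq h').\tag{4.4}$$
We also have $0\leq\partial_h^2f_L\leq1/h$, so $M_L\to M$ for $h>0$. Thus $M$ satisfies (4.4) as well. By Lemma 4.3, $M$ is jointly continuous in $h\in(0,1]$ and in the ferromagnetic kernel $U\in\ell^1$.

## 5. Field: Trading a Kac interaction for a field

A *Kac kernel* is a kernel $K=\kappa Q$ with $\kappa>0$, $Q\geq0$, $\hat Q\geq0$ and $\hat Q(0)=1$. On the torus, $v:=[Q]$ equals $Q(0)$, which is the maximum of $Q$.

Let $U$ be ferromagnetic, and let $h>0$ with $h+\kappa\leq1$. The *characteristic* started from $(U+K,h)$ is the path $(U+(1-t)K,h_t)$, $t\in[0,1]$, defined by
$$h_0=h,\qquad\dot h_t=\kappa M_t,\qquad M_t=M_L(U+(1-t)K,h_t).$$
Along it, we also track
$$E_t(p)=\frac1{\hat\Gamma_t^\perp(p)}-\frac1{\hat\Gamma_t^\perp(0)}=\frac{h_t}{M_t}\cdot\frac{\psi_t(p)}{1-\psi_t(p)}.\tag{5.1}$$

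**Lemma 5.1 (Characteristics).**

1. *For all $t\in[0,1]$, we have $|M_t^2-M_0^2|\leq Cv/h$.*
2. *For every $\mu>0$ there is $c_\mu>0$ with the following property. Suppose that $\min_tM_t\geq\mu$ and $\kappa v\leq c_\mu h^2$. If $E_1(p)+\omega_K(p)\geq h$, then $E_0(p)\geq h/2$.*

*Proof.* In a constant field, $K\mathbf m=\kappa M_te_1$. The motion of $h_t$ therefore cancels the transport term in (4.3). By (4.2) and Lemma 4.3, $|\dot M_t|\leq C\kappa v/h_t^2$. Hence
$$\Big|\frac{\mathrm d}{\mathrm dt}M_t^2\Big|\leq Cv\,\frac{\dot h_t}{h_t^2},$$
and (1) follows by integration.

For (2), take $F=\langle\sigma_0^2\rangle$ in (4.3) and differentiate along $g_x=e^{ip\cdot x}e_2$. Since $\nabla_g\mathbf m=\hat\Gamma^\perp(p)g$, the same cancellation leaves
$$\frac{\mathrm d}{\mathrm dt}\hat\Gamma_t^\perp(p)=-\hat K(p)\,\hat\Gamma_t^\perp(p)^2+O(\kappa v/h_t^3).$$

Suppose that $E_0(p)<h/2$. As long as $E_t(p)\leq h$, both $1/\hat\Gamma_t^\perp(p)$ and $1/\hat\Gamma_t^\perp(0)$ are at most $2h_t/\mu$. For small $c_\mu$ we then have
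$$|\dot E_t(p)+\omega_K(p)|\leq\frac{C\kappa v}{\mu^2h}\leq\frac h4.$$
As $\omega_K\geq0$, the function $E_t(p)$ never reaches $h$. Integrating up to $t=1$ gives $E_1(p)+\omega_K(p)<3h/4$. ∎

All our Kac kernels are built from the Fejér kernels
$$q_\ell(x)=\prod_{i=1}^d\ell^{-1}(1-|x_i|/\ell)_+,\qquad\ell\in\mathbb Z_{\geq2}.$$
These are probability kernels, and they satisfy
$$q_\ell(x)\leq\ell^{-d}\mathbf 1_{|x|_\infty<\ell},\qquad\hat q_\ell\geq0,\qquad1-\hat q_\ell(p)\geq c\min(1,\ell|p|)^2.\tag{5.2}$$

## 6. Field: Stability of order

Fix $\beta_->0$. By (2.1) and (5.2), there is $b>0$ such that the kernels
$$W_n(\beta)=\beta J-b\sum_{i\geq n}2^{-is}q_{2^i},\qquad n\geq1,$$
are ferromagnetic for all $\beta\geq\beta_-$. Put $t_n=b\sum_{i\geq n}2^{-is}$ and $\delta_n=2^{-n(d-s)}$.

**Lemma 6.1 (Mean-field equation).** *For every $\mu>0$ there are $C$ and $n_0$ with the following property. Let $\beta\geq\beta_-$ and $h\in(0,1/2]$, and suppose that $m:=M(\beta J,h)\geq\mu$. Then*
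$$|M(W_n(\beta),h+mt_n)-m|\leq C\delta_n\qquad(n\geq n_0).$$

*Proof.* Take $R>n$ and $L>2^R$. Start from $(W_{R+1},h)$ and follow the characteristics that remove $b2^{-is}q_{2^i}$, for $i=R,R-1,\dots,n$ in turn. We write $o(1)$ for terms that vanish when first $L\to\infty$ and then $R\to\infty$. The initial magnetisation is $m+o(1)$.

At stage $i$ we have $v=2^{-id}$. If $i<R$ and the magnetisation has so far stayed above $\mu/2$, then the field at the start of stage $i$ is at least $\frac12\mu b2^{-(i+1)s}$. By Lemma 5.1(1), the squared magnetisation changes in total by at most
$$C2^{-Rd}/h+C\sum_{i\geq n}2^{-i(d-s)}\leq o(1)+C\delta_n.$$
If $n_0$ is large, induction over the stages shows that the magnetisation does stay above $\mu/2$, and that it equals $m+O(\delta_n)+o(1)$ throughout.

The final field is therefore $(h+mt_n)(1+O(\delta_n)+o(1))$. We conclude by (4.4). ∎

*Proof of Proposition 2.4.* Let $m_0=\mathfrak m(\beta_0)>0$, and take $\beta_-=\beta_0/2$ and $\mu=m_0/2$. Letting $h\downarrow0$ in Lemma 6.1 gives
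$$M(W_n(\beta_0),m_0t_n)=m_0+O(\delta_n).\tag{6.1}$$

Suppose that $\beta_i\to\beta_0$ with $\mathfrak m(\beta_i)<m_0/2$. For each fixed $h\in(0,1]$ we have $M(\beta_iJ,h)\to M(\beta_0J,h)\geq m_0$. Hence there are fields $h_i\to0$ with $M(\beta_iJ,h_i)=m_0/2$. Applying Lemma 6.1 and letting $i\to\infty$ gives
$$M(W_n(\beta_0),m_0t_n/2)=m_0/2+O(\delta_n).$$
Together with (6.1), this says that doubling the field asymptotically doubles the magnetisation. For large $n$, this contradicts (4.4). So $\mathfrak m\geq m_0/2$ near $\beta_0$.

Now let $I$ be a compact interval with $\inf_I\mathfrak m>0$. Take $\beta\in I$ and a small $h>0$, and put $m=M(\beta J,h)\geq\mathfrak m(\beta)$. Choose $n$ with $2^{-nd}\asymp h$, so that $h/t_n\asymp\delta_n\asymp h^{1-s/d}$.

Apply (4.4) to $W_n(\beta)$ with the fields $\mathfrak m(\beta)t_n$ and $h+mt_n$. By Lemma 6.1 and its limit as $h\downarrow0$,
$$\log\frac m{\mathfrak m(\beta)}\leq(1-c)\log\frac m{\mathfrak m(\beta)}+C\delta_n,$$
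with constants that are uniform on $I$. Hence $m-\mathfrak m(\beta)\leq C\delta_n$. ∎

# Part II. The cascade

From now on, $I$ is the interval in Theorem 2.5.

## 7. Cascade: Slowly varying families

A *family* is a collection of smooth functions on $I$, indexed by all large $L$ and possibly by further labels, such as sites or momenta. Bounds on a family are always uniform in those labels.

**Definition 7.1 (The class $\mathcal S_\alpha$).** Let $\alpha\geq0$. A family $u$ belongs to $\mathcal S_\alpha$ if there is $b\in\mathbb R$ such that $\|u\|_{C^k}\leq L^{b+\alpha k+o(1)}$ for every fixed $k$.

**Lemma 7.2 (Closure properties).**

1. *The class $\mathcal S_\alpha$ is closed under finite products, multiplication by polynomially bounded constants, and sums over polynomially many labels.*
2. *If $u\in\mathcal S_\alpha$ and $\|u\|_{C^0}\leq L^{b+o(1)}$, then Definition 7.1 holds with this value of $b$.*
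3. *Let $u\in\mathcal S_{\alpha'}$ for some $\alpha'$. Suppose that for every $R$ there is $u_R\in\mathcal S_\alpha$ with $\|u-u_R\|_{C^0}=O(L^{-R})$. Then $u\in\mathcal S_\alpha$.*
4. *Let $u\in\mathcal S_\alpha$ satisfy $\min_Iu\geq L^{-C}$ and $\max_Iu\leq L^{\gamma+o(1)}\min_Iu$. Then $1/u\in\mathcal S_{\alpha+\gamma}$.*

*Proof.* Item (1) is the Leibniz rule. Item (2) follows from (3.2) by taking $n$ large.

For (3), choose $b\geq0$ with $\|u\|_{C^0}\leq L^b$, and assume without loss of generality that $\alpha'\geq\alpha$. By (2),
$$\|u_R\|_{C^k}\leq L^{b+\alpha k+o(1)},\qquad\|u-u_R\|_{C^k}\leq L^{-R+\alpha'k+o(1)}.$$
Given $k$, take $R\geq\alpha'k$.

For (4), we may normalise so that $\max_Iu=1$. Then $\|u\|_{C^k}\leq L^{\alpha k+o(1)}$ by (2). The chain rule gives $\|1/u\|_{C^k}\leq L^{\gamma(k+1)+\alpha k+o(1)}$. ∎

## 8. Cascade: Levels and the infrared estimate

### 8.1. Construction of the levels

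Define
$$Q_\ell=(1-2^{-s})\sum_{i\geq0}2^{-is}q_{2^i\ell},\qquad\bar s=\min(s,2).$$
For $2\leq\ell\leq L$, the bounds (5.2) give
$$Q_\ell(x)\leq C\ell^s|x|^{-d-s},\qquad[Q_\ell]\leq C\ell^{-d},\qquad1-\hat Q_\ell(p)\geq c\min(1,\ell|p|)^{\bar s}.\tag{8.1}$$
For the last bound, keep a single term of the sum. If $s\geq2$, keep $i=0$. Otherwise, keep the first $i$ with $2^i\ell|p|\geq1$.

Fix an integer $T\geq1$. For $0\leq j\leq T$, set
$$\varepsilon=\frac{d-s}{6s},\qquad a_j=\nu(1+\varepsilon)^{j-T},\qquad\kappa_j=L^{-a_j}.$$
Thus $\kappa_{j+1}=\kappa_j^{1+\varepsilon}$ and $\kappa_T=h_L$. Let
$$\ell_j=\lfloor b\kappa_j^{-1/s}\rfloor,\qquad K_j=\kappa_jQ_{\ell_j},\qquad U_j=\beta J-\sum_{i=j}^{T-1}K_i.$$
By (2.1) and (8.1), we may choose $b=b(T,I)>0$ so that every $U_j$ is ferromagnetic for all $\beta\in I$. The kernels $K_j$ do not depend on $\beta$. We have $U_{j+1}=U_j+K_j$ and $U_T=\beta J$.

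A *model of level $j$* is a pair $(U_j,\lambda\kappa_j)$ with $\beta\in I$ and $\lambda\in[1/B,B]$. A statement about a level is meant to hold for every fixed $B$ and all large $L$, uniformly in $\beta$ and $\lambda$. Constants may depend on $B$ and $T$.

Write $v_j=[Q_{\ell_j}]$. If $h\asymp\kappa_{j+1}$, then (8.1) gives
$$\frac{v_j}{\kappa_j}=O(\kappa_j^{6\varepsilon}),\qquad\frac{v_j}h=O(\kappa_j^{5\varepsilon}),\qquad\frac{\kappa_jv_j}{h^2}=O(\kappa_j^{4\varepsilon}).\tag{8.2}$$

**Lemma 8.1 (All levels are magnetised).** *At every level, $M_L\geq c$. The same holds along the characteristic that removes $K_j$ from a model of level $j+1$, and this characteristic ends at a model of level $j$.*

*Proof.* At level $T$, use the lower bound in (3.1) and then (4.4).

Suppose that the bound holds at level $j+1$. By Lemma 5.1(1) and (8.2), it persists along the characteristic, with a smaller constant. The final field is therefore comparable to $\kappa_j$. Finally, (4.4) extends the bound to all models of level $j$. ∎

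### 8.2. The infrared estimate

For a model of level $j<T$, define $\Psi_j(p)=\psi(p)+1-\hat Q_{\ell_j}(p)$.

**Lemma 8.2 (Infrared estimate).** *At every level $j<T$ and for all $p$,*
$$c\min\Big(1,\frac{\kappa_0|p|^{\bar s}}{\kappa_j}\Big)\leq\Psi_j(p)\leq C\log L\cdot\min\Big(1,\frac{|p|^{\bar s}}{\kappa_j}\Big).$$

*Proof.* Clearly $\Psi_j\leq2$. By Lemmas 4.4(2) and 8.1,
$$\kappa_j\Psi_j\leq C\omega_{U_j}+\omega_{K_j}\leq C\omega_{\beta J}.$$
By (2.1), $\omega_{\beta J}(p)\leq C|p|^{\bar s}\log L$. This proves the upper bound.

If $s\leq2$ or $j=0$, the lower bound follows from (8.1) alone. Suppose that $s>2$ and that the lower bound holds at level $j$. Take a model of level $j+1$, with field $h$, and follow its characteristic. By (5.1), Lemma 8.1 and the induction hypothesis,
$$E_1(p)+\omega_{K_j}(p)\geq c\min(\kappa_j,\kappa_0|p|^2).$$
Let $p_*=(C_1\kappa_{j+1}/\kappa_0)^{1/2}$, with $C_1$ a large constant. For $|p|\geq p_*$ the right-hand side exceeds $h$. Lemma 5.1(2) applies by (8.2) and gives $E_0(p)\geq h/2$. By (5.1), the model of level $j+1$ thus has $\psi(p)\geq c$ for $|p|\geq p_*$.

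For $0<|p|<p_*$, let $n=\lceil p_*/|p|\rceil$. Since $p_*\to0$, the vector $np$ is a momentum in $(-\pi,\pi]^d$ of norm at least $p_*$. By Lemma 4.4(2),
$$\psi(p)\geq n^{-2}\psi(np)\geq c|p|^2/p_*^2.$$
This is the lower bound at level $j+1$. ∎

## 9. Cascade: Transferring regularity

Call level $j$ *$\alpha$-regular* if, for every $n$, the family $\beta\mapsto\langle\sigma_A\rangle_{U_j,\lambda\kappa_j}$ belongs to $\mathcal S_\alpha$. Its labels are $\lambda$ and the lists $A$ of length $n$.

**Proposition 9.1 (Inductive step).** *If level $j<T$ is $\alpha$-regular, then level $j+1$ is $(\alpha+a_0)$-regular.*

*Proof.* Write $U=U_j$, $K=K_j=\kappa Q$, $v=v_j$ and $h=\lambda\kappa^{1+\varepsilon}$. Let $M'=M_L(U+K,h)$.

**Step 1: The self-consistent field.** Define
$$\Xi(H)=\frac{h+\kappa M_L(U,H)}H.$$
By Lemma 4.4(3), $H\Xi'(H)/\Xi(H)\leq-M_L(U,H)^2/8$. So $\Xi$ decreases strictly from $\infty$ to $0$, and there is a unique $H=H(\beta)$ such that
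$$H=h+\kappa M,\qquad M:=M_L(U,H).\tag{9.1}$$

Along the characteristic from $(U+K,h)$ we have $M_t=M'+O(\kappa^{5\varepsilon})$, by Lemmas 5.1 and 8.1 and by (8.2). Its final field $h_1$ therefore satisfies $\Xi(h_1)=1+O(\kappa^{5\varepsilon})$. On fields comparable to $\kappa$, the logarithmic derivative of $\Xi$ is at most $-c$. It follows that
$$H=h+\kappa M'+O(\kappa^{1+5\varepsilon}).\tag{9.2}$$
In particular, $(U,H)$ is a model of level $j$.

**Step 2: Correlations at $(U,H(\beta))$ belong to $\mathcal S_\alpha$.** Let $F_A(\beta,y)=\langle\sigma_A\rangle_{U,y\kappa}$. Each derivative $\partial_y^nF_A$ is a sum of polynomially many products of level $j$ correlations, so it belongs to $\mathcal S_\alpha$. By Lemma 4.3 and (4.1), it is $O(\kappa^{1-|A|})$. Lemma 7.2(2) then gives, for all $k$ and $n$,
$$|\partial_\beta^k\partial_y^nF_A|\leq\kappa^{1-|A|}L^{\alpha k+o(1)}.\tag{9.3}$$

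The function $y(\beta)=H(\beta)/\kappa$ solves $y=h/\kappa+F(\beta,y)$, where $F=F_{(0,1)}$ is the magnetisation. At the solution, Lemma 4.4(3) and (9.1) give
$$1-\partial_yF\geq M^2/8\geq c.$$
So $y$ is smooth. Differentiating the equation $k$ times expresses $(1-\partial_yF)y^{(k)}$ as a finite linear combination of terms
$$\partial_\beta^{k_0}\partial_y^nF\cdot y^{(k_1)}\cdots y^{(k_n)},\qquad k_0+\dots+k_n=k,\quad1\leq k_1,\dots,k_n<k.$$
By induction, $|y^{(k)}|\leq L^{\alpha k+o(1)}$. The chain rule and (9.3) now show that $F_A(\beta,y(\beta))$ belongs to $\mathcal S_\alpha$.

**Step 3: The propagator.** Let $\Gamma$ be the covariance at $(U,H)$. By Lemma 4.4 and (9.1), the norm of $K\Gamma$ on $\ell^\infty$ is at most $\kappa M/H=1-h/H$. We may thus define
$$G=(1-K\Gamma)^{-1}Q.$$
Since $H/h\asymp\kappa^{-\varepsilon}$, each spin component of $G$ satisfies
$$\|G\|_1\leq C\kappa^{-\varepsilon},\qquad\kappa^{-1}[G]\leq C\kappa^{-1-\varepsilon}v\leq C\kappa^{5\varepsilon}.\tag{9.4}$$

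We claim that the entries of $G$ belong to $\mathcal S_{\alpha+a_0}$. By Fourier inversion, it suffices to treat the reciprocals of
$$D^\parallel=1-\hat K\hat\Gamma^\parallel,\qquad D^\perp=1-\hat K\hat\Gamma^\perp.$$
Both $D^\parallel$ and $D^\perp$ belong to $\mathcal S_\alpha$ by Step 2. The first lies in $[c,1]$ by Lemma 4.4(3). For the second, the Ward identity and (9.1) give
$$D^\perp=1-(1-h/H)\,\hat Q\,(1-\psi).$$
The three factors lie in $[0,1]$. Hence $D^\perp\asymp\kappa^\varepsilon+\Psi_j$. By Lemma 8.2, for every $p$,
$$\max_ID^\perp(p)\leq C\kappa_0^{-1}\log L\cdot\min_ID^\perp(p).$$
As $\kappa_0^{-1}=L^{a_0}$, the claim follows from Lemma 7.2(4).

**Step 4: The auxiliary field.** Sample $\sigma$ from $\langle\cdot\rangle_{U+K,h}$. Independently, let $\xi$ be a centred Gaussian field whose $N$ components are independent, each with covariance $K$. Put
$$\varphi=K\sigma+\xi,\qquad z=\kappa^{-1}\big(\varphi+(h-H)e_1\big).$$
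Given $\sigma$, the law of $\varphi$ has density $\exp(\varphi\cdot\sigma-\frac12\sigma\cdot K\sigma)$ with respect to the law of $\xi$. This cancels the interaction $K$. Given $z$, the spins therefore have law $\langle\cdot\rangle_{U,He_1+\kappa z}$, and
$$\langle\sigma_A\rangle_{U+K,h}=\mathbb E\,\langle\sigma_A\rangle_{U,He_1+\kappa z}.\tag{9.5}$$

We next show that $z$ is small. Let $\delta=\kappa^{5\varepsilon/2}$. By (9.2),
$$z=Q(\sigma-M'e_1)+\xi/\kappa+O(\delta^2).$$
Each entry of $\xi/\kappa$ has variance $v/\kappa\leq C\delta^2$. The kernel $Q$ has sum one and maximum $v$. So by Lemma 4.3 and (4.1), for $n\geq2$, the $n$-th cumulant of $(Q\sigma)_a$ is at most $C_n(v/h)^{n-1}\leq C_n\delta^n$ in modulus. Hence $\mathbb E|z_a|^n\leq C_n\delta^n$ for all $n$.

There are $NL^d$ indices, and $\kappa$ is a fixed negative power of $L$. Taking a sufficiently high moment therefore gives
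$$\mathbb E\|z\|^n\leq C_nr^n\quad\text{for all }n,\qquad r:=\kappa^{2\varepsilon}.\tag{9.6}$$

Write the Taylor expansion of the conditional magnetisation as
$$\langle\sigma\rangle_{U,He_1+\kappa z}=Me_1+\kappa\Gamma z+\mathcal N(z),\qquad\mathcal N(z)=\sum_{i=2}^{m-1}\mathcal N_i(z)+O(\|z\|^m).\tag{9.7}$$
Here $\mathcal N_i$ is homogeneous of degree $i$. Since $H\asymp\kappa$, Lemma 4.3 gives $\|\mathcal N_i(z)\|\leq C_i\|z\|^i$ for all complex $z$. The remainder bound holds for *all* real $z$. For small $z$ it is Cauchy's estimate, and otherwise it follows from $\|\langle\sigma\rangle\|\leq1$.

In the same way, for all real $z$, the function $\langle\sigma_A\rangle_{U,He_1+\kappa z}$ equals its Taylor polynomial of degree $m-1$ up to $O(\kappa^{1-|A|}\|z\|^m)$. All Taylor coefficients in these two expansions belong to $\mathcal S_\alpha$, by Step 2.

**Step 5: Integration by parts.** By (9.1), $\xi/\kappa=z-Q(\sigma-Me_1)$. Let $P$ be a polynomial. Gaussian integration by parts in $\xi$, followed by conditioning on $z$, gives
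$$\mathbb E\big[(z-K\Gamma z-Q\mathcal N(z))_a\,P(z)\big]=\kappa^{-1}\,\mathbb E\,(Q\nabla P)_a(z).$$
Apply $(1-K\Gamma)^{-1}$ in the index $a$. Then replace $P$ by $\partial_aP$ and sum over $a$. If $P$ is homogeneous of degree $n\geq1$, Euler's identity yields
$$n\,\mathbb EP=\mathbb E\,\nabla_{G\mathcal N(z)}P+\kappa^{-1}\,\mathbb E\,\Delta_GP,\qquad\Delta_G=\sum_{a,b}G_{ab}\partial_a\partial_b,\tag{9.8}$$
where derivatives are now taken in $z$.

Define the *weight* of a homogeneous polynomial of degree $n$ by
$$w(P)=r^n\sup\{|P(z)|:z\text{ complex},\ \|z\|\leq1\}.$$
By (9.6), $|\mathbb EP|\leq C_nw(P)$. Cauchy's estimates, applied as in (4.1) and (4.2), combine with (9.4) to give
$$w(\nabla_{G\mathcal N_i}P)\leq C\kappa^{-\varepsilon}r^{i-1}w(P)\leq C\kappa^\varepsilon w(P)\qquad(i\geq2),$$
$$w(\kappa^{-1}\Delta_GP)\leq C\kappa^{5\varepsilon}r^{-2}w(P)=C\kappa^\varepsilon w(P).$$
The remainder in (9.7) contributes at most $C\kappa^{-\varepsilon}r^{m-1}w(P)$ to (9.8). These constants depend on the degrees and on $m$, but not on $L$.

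Thus, up to an arbitrarily high power of $\kappa$, the identity (9.8) replaces $\mathbb EP$ by a bounded number of expectations of homogeneous polynomials. Each of them has weight at most $C\kappa^\varepsilon w(P)$.

**Step 6: Conclusion.** Fix $R$. Expand the integrand in (9.5) to a high order $m$. Apply (9.8), truncated at order $m$, to every term of positive degree. Repeat this for $t$ rounds, setting aside the constant terms as they appear.

The terms of positive degree that remain have total expectation $O(\kappa^{1-|A|+\varepsilon t})$. If $m$ and $t$ are large enough, these terms and all truncation errors are $O(L^{-R})$.

The constant terms are sums of polynomially many products of bounded length, whose form does not depend on $\beta$. Their factors are Taylor coefficients from Step 4, entries of $G$, numerical constants and powers of $\kappa$. By Steps 2 and 3 and Lemma 7.2(1), their sum belongs to $\mathcal S_{\alpha+a_0}$.

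Finally, $\langle\sigma_A\rangle_{U+K,h}$ belongs to $\mathcal S_d$, because the total energy is $O(L^d)$. Lemma 7.2(3) shows that it belongs to $\mathcal S_{\alpha+a_0}$. ∎

*Proof of Theorem 2.5.* By Lemma 4.3 with $V=J$, level $0$ is $2a_0$-regular. Applying Proposition 9.1 a total of $T$ times shows that level $T$ is $\alpha_T$-regular, where
$$\alpha_T=(T+2)\,a_0=(T+2)\,\nu\,(1+\varepsilon)^{-T}.$$
The pair $(\beta J,h_L)$ is a model of level $T$, and its correlations are bounded by one. By Lemma 7.2(2),
$$|\partial_\beta^k\langle\sigma_A\rangle_{\beta J,h_L}|\leq L^{\alpha_Tk+o(1)}.$$
The left-hand side does not depend on $T$, and $\alpha_T\to0$ as $T\to\infty$. ∎
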